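\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\V}{\mathcal V}
\newcommand{\fm}{\mathfrak m}
\newcommand{\db}{\bar\partial}
\newcommand{\mat}[4]{\begin{pmatrix}#1&#2\\#3&#4\end{pmatrix}}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\adj}{adj}

\begin{document}

\title{Sharp long-time asymptotics and soliton resolution for the Sasa--Satsuma equation with arbitrary Schwartz data}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{quote}
{\bfseries Abstract.} We study the Sasa--Satsuma equation on the line with no spectral assumption on the Schwartz initial datum. Outside a compact null set of velocities we find the leading term of the solution with the optimal error $O(t^{-3/2}\ln^2t)$, and we correct the known formula for this term. We then show that every local limit of the solution is a multisoliton. Resolution into solitons and radiation holds in $L^2$ exactly when the inverse transmission coefficient has no singular inner factor, and such a factor can occur.
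\end{quote}

\section{Introduction}

The description of solutions of integrable equations for large time in terms of scattering data goes back to Zakharov and Manakov \cite{ZM}. It became a rigorous theory with the steepest descent method of Deift and Zhou \cite{DZ} for Riemann--Hilbert (RH) problems. The $\db$ version of the method \cite{MM,DMM} later gave soliton resolution for the focusing NLS equation \cite{BJM} and the focusing mKdV equation \cite{CL}. These two results require generic data: the inverse transmission coefficient $a(k)$ must have finitely many zeros, none of them real. Schwartz data can violate both conditions \cite{Z1}, and special cases of this were studied by Kamvissis \cite{K1,K2}. Recent results without spectral assumptions concern self-adjoint Lax operators, as for the Benjamin--Ono equation \cite{GGM} and the defocusing NLS equation \cite{XC}. We know of no such result for a focusing Zakharov--Shabat system.

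This paper deals with the Sasa--Satsuma (SS) equation \cite{SS}
\begin{equation}\label{SS}
u_t=u_{xxx}+6|u|^2u_x+3u(|u|^2)_x,\qquad u(x,0)=u_0(x)\in S(\R),
\end{equation}
which models short optical pulses and reduces to the focusing mKdV equation for real $u$. Assuming that $a$ has no zeros, Guo, Liu and Wang \cite{GLW} gave an asymptotic formula with error $O(t^{-1}\ln t)$ for $0<x/t\le M$; see also \cite{LGX}. Under the same assumption, Huang and Lenells \cite{HL} found a complete expansion for $|x|\le Mt^{1/3}$. Xun and Fan \cite{XF} allowed finitely many simple nonreal zeros, with error $O(t^{-3/4})$ in the oscillatory region.

Our aim is to treat every $u_0\in S(\R)$. The zeros of $a$ determine a compact set $\V$ of velocities, of measure zero. Theorem \ref{main} gives
\[
u(x,t)=t^{-1/2}u_{as}(x,t)+O(t^{-3/2}\ln^2t)
\]
uniformly for $x/t$ in any closed subset of $\R$ contained in $(0,\infty)\setminus\V$, and this error is optimal. If $0\notin\V$, the theorem also reaches the sector of \cite{HL}, so for the data of \cite{GLW} the two results cover the whole line. Our $u_{as}$ is not the coefficient of \cite{GLW}. That paper, following \cite{GL}, replaces a $2\times2$ matrix function $\delta$ by $\det\delta$. This loses a rotation of the polarization, and we show that the resulting formula fails at leading order even for small data.

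Theorem \ref{res} includes the velocities in $\V$. It gives the limiting distribution of the mass among velocities and shows that all local limits of $u$ are multisolitons, possibly of infinite order. It also shows that $u$ resolves in $L^2$ into its solitons and its radiation if and only if $a$ has no singular inner factor. We construct a real Schwartz datum with such a factor, so soliton resolution in $L^2$ is false in general, already for the mKdV equation. The closest phenomenon known to us is the slow decay of the rogue waves of infinite order \cite{BM2}, which are not Schwartz functions.

Two things are not proved. We give no rate of convergence for $x/t\in\V$. Also, when an atom of the singular factor has exactly the velocity of an eigenvalue, we do not determine the parameters of the limiting multisolitons at that velocity.

The main idea is to avoid dividing by $a$. We work with the bounded matrix of analytic Jost columns and split the scattering data by Hardy space factorization. As in \cite{Z1,BM1}, no residue conditions are needed. The local model is that of Its \cite{Its}, with parameters depending on $k$, a device used for instance in \cite{KKMST}. Logarithmic corrections of the kind found here are known for scalar defocusing equations \cite{DZ2}, and trace formulas with a general measure appear in \cite{KT}.

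Section 2 sets up the RH problem. Section 3 contains the steepest descent analysis, and Section 4 treats soliton resolution. The model problem is solved in the appendix.

\section{Riemann--Hilbert problem}

Throughout, $u$ is the global solution of \eqref{SS} in $C^\infty([0,\infty);S(\R))$; see \cite{La} for the Cauchy problem. It conserves $\int|u|^2$ and $\int(|u_x|^2-2|u|^4)$, so it is bounded in $H^1$. We write $k=\xi+i\eta$, $X^*(k)=X(\bar k)^\dagger$, and $|X|$ for the operator norm. Matrices of order three are split into blocks of sizes two and one.

\subsection{Lax pair and Jost solutions}

Let $\sigma=\diag(1,1,-1)$, $q=(u,\bar u)^T$ and $U=\left(\begin{smallmatrix}0&q\\-q^\dagger&0\end{smallmatrix}\right)$. The Lax pair is
\begin{equation}\label{lax}
\begin{aligned}
\psi_x&=(-ik\sigma+U)\psi,\\
\psi_t&=\big(4ik^3\sigma-4k^2U-2ik\sigma(U_x-U^2)+U_{xx}-2U^3+[U,U_x]\big)\psi .
\end{aligned}
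\end{equation}
With $\theta=kx-4k^3t$ and $\psi=\mu e^{-i\theta\sigma}$, the first equation becomes
\begin{equation}\label{xeq}
\mu_x+ik[\sigma,\mu]=U\mu .
\end{equation}
We recall the standard facts on direct scattering \cite{GLW,HL}. For real $k$, the solutions $\mu_1,\mu_2$ that tend to $I$ as $x\to-\infty$ and $x\to+\infty$, respectively, take values in $SU(3)$, and
\[
\mu_1=\mu_2e^{-i\theta\sigma}s(k)e^{i\theta\sigma},\qquad s=\mat A{*}b{\bar a},\qquad a=\det A .
\]
The row $b$ is a Schwartz function, $A^\dagger A=I-b^\dagger b$, and $|a|^2=1-|b|^2$. Where $a\neq0$, the reflection coefficient is $\rho=b/\bar a$.

Let $F$ consist of the first two columns of $\mu_1$, let $f$ be the third column of $\mu_2$, and let $K$ consist of the first two rows of $\mu_2^{-1}$. They are analytic in $\C_+$, smooth up to $\R$ and of full rank, with $KF=A$ and $Kf=0$. Put $m=(F,f)$, and let a subscript $0$ on $m,F,f,K$ mean $x=t=0$. Then $\det m=a$ and
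\begin{align}
m^\dagger m&=\mat I{b^\dagger e^{-2i\theta}}{be^{2i\theta}}1,\qquad k\in\R,\label{gram}\\
m(x,t;k)&=\Psi(x,t;k)\,m_0(k)\,e^{i\theta\sigma},\label{entire}
\end{align}
where $\Psi$ solves \eqref{lax} with $\Psi(0,0;k)=I$, so that it is entire and invertible. These relations take the place of the jump and residue conditions. As $k\to\infty$,
\begin{equation}\label{rec}
m=I+\frac{m_1}k+O(k^{-2}),\qquad u=2i(m_1)_{13},\qquad \int_x^\infty|u|^2=i(m_1)_{33}.
\end{equation}
Finally $m(k)=\varsigma\,\overline{m(-\bar k)}\,\varsigma$, where $\varsigma$ exchanges the first two coordinates. We call this, and the corresponding property of a block, the mirror symmetry.

\begin{lemma}\label{apriori}
For $k\in\C_+$, $F^\dagger F$ is nonincreasing and $|f|$ is nondecreasing in $x$. Moreover $|F|,|f|,|A|\le1$ and, uniformly in $x,t$ and $\eta\ge1$,
\begin{equation}\label{unif}
|m(x,t;i\eta)-I|\le C\eta^{-1/2},\qquad |a(i\eta)-1|\le\|u\|_2^2/\eta .
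\end{equation}
The same holds for any potential in $L^1\cap L^2$.
\end{lemma}

\begin{proof}
Let $F_3$ be the last row of $F$ and $\tilde f=(f_1,f_2)^T$. By \eqref{xeq}, $(F^\dagger F)_x=-4\eta F_3^\dagger F_3$ and $(|f|^2)_x=4\eta|\tilde f|^2$. This gives the first assertions, since $A$ is the limit of the upper block of $F$ as $x\to+\infty$. Next,
\[
\tilde f=-\int_x^\infty e^{2ik(x'-x)}qf_3\,dx',\qquad f_3=1+\int_x^\infty q^\dagger\tilde f\,dx' .
\]
Hence $|\tilde f|\le\|q\|_2/(2\sqrt\eta)$, $\|\tilde f\|_2\le\|q\|_2/(2\eta)$ and $|f_3-1|\le\|u\|_2^2/\eta$. The columns of $F$ are treated alike, and $a=\lim_{x\to-\infty}f_3$.
\end{proof}

\subsection{Factorization of the scattering data}

We use the standard theory of Hardy spaces \cite{RR}. Let $Z$ be the zero set of $a$ in $\overline{\C}_+$. It is compact, and $Z\cap\R$ has measure zero. Let $k_j=\xi_j+i\eta_j$ be the zeros in $\C_+$ (the eigenvalues), repeated according to multiplicity. Since $|a|\le1$ and $a(\infty)=1$, the canonical factorization of $a$ is
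\begin{equation}\label{can}
a(k)=\prod_j\frac{k-k_j}{k-\bar k_j}\;\exp\Big(i\int_\R\frac{\nu(\xi)\,d\xi+d\omega(\xi)}{\xi-k}\Big),\qquad \nu=-\frac1\pi\ln|a| .
\end{equation}
Here $\sum\eta_j<\infty$, $\nu\in L^1$, and $\omega\ge0$ is a finite singular measure on $Z\cap\R$, which describes the singular inner factor. The coefficient of $1/k$ gives
\begin{equation}\label{trace}
\|u_0\|_2^2=2\sum_j\eta_j+\int_\R\nu\,d\xi+\omega(\R).
\end{equation}
Define the velocity of a spectral point, and the exceptional set, by
\[
v(k)=12\xi^2-4\eta^2,\qquad \V=v(Z).
\]
The set $\V$ is compact and has measure zero.

We shall often use the reflection principle. If $X^{\pm1}$ are bounded and analytic above a real interval and $X$ is unitary a.e.\ on it, then $(X^*)^{-1}$ continues $X$ analytically across the interval. A bounded analytic matrix in $\C_+$ is \emph{inner} if it is unitary a.e.\ on $\R$, and \emph{normalized} if it tends to $I$ as $k\to i\infty$. By reflection, a normalized inner matrix with determinant $1$ equals $I$. Also, inner matrices whose determinants divide $a$ are analytic and uniformly bounded in a fixed neighborhood of $\infty$. Their convergence in $\C_+$ therefore implies convergence of their Laurent coefficients at $\infty$.

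The next lemma is a form of Potapov's factorization \cite{Po}.

\begin{lemma}\label{pot}
Let $B$ be the Blaschke product of some of the $k_j$, taken with full multiplicity. Let $X$ be a square matrix, analytic near each of these points, whose determinant vanishes there to the same order as $B$. There is a unique normalized inner matrix $\Theta=\Theta[X]$ such that $\det\Theta=B$ and $X\Theta^{-1}$ is analytic at these points. It has the form
\begin{equation}\label{BP}
\Theta=\cdots\Big(I-\frac{2i\eta_2}{k-\bar k_2}\Pi_2\Big)\Big(I-\frac{2i\eta_1}{k-\bar k_1}\Pi_1\Big),
\end{equation}
where the product runs over the zeros of $B$ and the $\Pi_j$ are orthogonal projections of rank one. If $G$ is analytic and invertible near each zero, then $\Theta[GX]=\Theta[X]$. If matrices $X_n$ of the same kind tend to $X$ uniformly near each zero, then $\Theta[X_n]\to\Theta[X]$.
\end{lemma}

\begin{proof}
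Let $\Pi_1$ project onto a line in $\ker X(k_1)$, divide $X$ on the right by the first factor, and continue. The product converges because $\sum\eta_j<\infty$, and it is unitary on $\R\setminus Z$. If $\Theta'$ is another solution, then $\Theta'\Theta^{-1}=\Theta'\adj\Theta/B$ is analytic in $\C_+$. It is therefore bounded, and so equals $I$. Invariance under $G$ follows from uniqueness. Any Montel limit of $\Theta[X_n]$ is a normalized contraction with determinant $B$, hence inner. Since the divisibility of $X_n\adj\Theta[X_n]$ by $B$ passes to the limit, this limit is $\Theta[X]$.
\end{proof}

For real $\zeta\notin\V$, let $a_\zeta$ be the part of \eqref{can} coming from the points with $v<\zeta$, and let $\check a_\zeta=a/a_\zeta$. Both have modulus between $|a|$ and $1$. As $Z$ does not meet $\{v=\zeta\}$, $|a_\zeta|$ is bounded below on $\{v\ge\zeta\}$ and $|\check a_\zeta|$ on $\{v\le\zeta\}$.

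\begin{proposition}\label{part}
For $\zeta\notin\V$ there is a unique factorization $A=\check A_\zeta A_\zeta$ into bounded analytic matrices such that $A_\zeta$ is normalized, $\det A_\zeta=a_\zeta$, and a.e.\ on $\R$
\begin{equation}\label{Az}
A_\zeta^\dagger A_\zeta=\begin{cases}I-b^\dagger b,&v<\zeta,\\ I,&v>\zeta.\end{cases}
\end{equation}
Both factors are contractions with the mirror symmetry. Moreover, $A_\zeta$ continues analytically across $\R\cap\{v>\zeta\}$, and $\check A_\zeta$ across $\R\cap\{v<\zeta\}$.
\end{proposition}

\begin{proof}
The right side of \eqref{Az} is bounded and positive, and the logarithm of its determinant is integrable. By the Wiener--Masani theorem it equals $O^\dagger O$, with $O$ bounded and analytic and $\det O$ outer. Then $X=AO^{-1}$ is in the Smirnov class and is a contraction on $\R$, hence in $\C_+$. Up to a constant, $\det X=\iota\check a_\zeta$, where $\iota$ is the inner part of $a_\zeta$.

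Let $H^2$ be the Hardy space of rows of length two. By the Beurling--Lax theorem, the closure of $H^2X+\iota H^2$ is $H^2\Theta$ for an inner $\Theta$. Thus $X\Theta^{-1}$ and $\iota\Theta^{-1}$ are bounded and analytic. So $\det\Theta$ divides both $\iota\check a_\zeta$ and $\iota^2$, and therefore divides $\iota$. Conversely, the determinant of any two rows of $H^2\Theta$ lies in $\iota H^1$, so $\iota$ divides $\det\Theta$. The matrix $\Theta O$ is analytic at $\infty$ by reflection. Multiplying it on the left by a unitary constant gives $A_\zeta$.

By \eqref{Az}, both factors are contractions and $\check A_\zeta$ is unitary on $\R\cap\{v<\zeta\}$. Reflection gives the continuations. For a second factorization, $A_\zeta'A_\zeta^{-1}=(\check A_\zeta')^{-1}\check A_\zeta$ is bounded by both $1/|a_\zeta|$ and $1/|\check a_\zeta|$. It is thus a normalized inner matrix with determinant $1$, and equals $I$. Uniqueness implies the symmetry.
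\end{proof}

If $Z=\emptyset$ and $\zeta>0$, then $A_\zeta^{-1}$ is the matrix $\delta$ of \cite{GLW}.

\subsection{Extension of the reflection data}

A smooth function on $\overline{\C}_+$ is \emph{flat} if it vanishes to infinite order on $\R$, and \emph{almost analytic} if its $\db$ derivative is flat. By Borel's lemma, every smooth function on $\R$ has an almost analytic extension, unique up to a flat term. We need extensions that also record the norming constants.

\begin{lemma}\label{ext}
There are almost analytic extensions $\beta$ of $b^\dagger$ and $\gamma$ of $b$, mirror symmetric, of Schwartz class and zero for large $\eta$, such that
\[
(f-F\beta e^{-2i\theta})/a\quad\text{and}\quad(F-f\gamma e^{2i\theta})A^{-1}
\]
extend smoothly to $\overline{\C}_+$ for all $x,t$, and for every $n$
\begin{equation}\label{flat}
|a^{-1}\db\beta|+|(\db\gamma)A^{-1}|\le C_n\eta^n(1+|k|)^{-3}.
\end{equation}
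\end{lemma}

\begin{proof}
At $x=t=0$, take almost analytic extensions $g$ of the third column of $\mu_1$ and $h$ of the third row of $\mu_2^{-1}$. Since $F_0$ and $f_0$ have full rank, flat corrections achieve $\det(F_0,g)=hf_0=1$ everywhere. Then $G_1=(F_0,g)$ and $G_2=\binom{K_0}{h}^{-1}$ are invertible, and
\begin{equation}\label{tri}
m_0=G_1\mat I\beta0a=G_2\mat A0\gamma1
\end{equation}
defines smooth extensions $\beta,\gamma$ of $b^\dagger,b$. The smoothness of the two quotients follows from \eqref{entire}. Applying $\db$ to \eqref{tri} shows that $a^{-1}\db\beta$ and $(\db\gamma)A^{-1}$ are blocks of the flat matrices $-G_j^{-1}\db G_j$.

Away from $Z$, all almost analytic extensions have these properties. We may therefore patch $\beta,\gamma$, outside a compact neighborhood of $Z$, to Schwartz extensions supported in $\eta\le1$. Averaging with the mirror images gives the symmetry.
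\end{proof}

Near a given point of $Z$ we can instead take $g,h$ to be analytic scalar multiples of constant vectors. So \eqref{tri} also has a \emph{local analytic version}, whose terms are analytic in $\C_+$ and smooth up to $\R$.

\section{Long-time asymptotic analysis}

Fix a closed set $\mathcal I\subset\R$ disjoint from $\V$. It may be unbounded and may contain $0$. Put
\[
\zeta=x/t,\qquad k_0=\sqrt{|\zeta|/12},\qquad\lambda=tk_0,\qquad\tau=tk_0^3 .
\]
We assume that $\zeta\in\mathcal I$, $t\ge1$ and $\tau$ is large. Then $\lambda=t^{2/3}\tau^{1/3}$ is large too. Constants depend only on $u_0$ and $\mathcal I$. The signature table is given by
\[
|e^{2i\theta}|=e^{2t\eta(v(k)-\zeta)},
\]
and for $\zeta>0$ the stationary points are $\pm k_0$.

\subsection{Transformations of the RH problem}

Let $\ell(k)=\min|k\pm k_0|$ if $\zeta>0$, and $\ell(k)=|k|+k_0$ if $\zeta<0$. An elementary computation gives $|v-\zeta|\ge\ell(\ell+k_0)$ when $\eta\le\ell/4$. On a fixed bounded neighborhood $\mathcal O$ of $Z$ we have
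\[
|v-\zeta|\ge c(1+|\zeta|)\ge2c_1\ell(\ell+k_0)
\]
for some $c_1\in(0,1/2)$. Take a smooth nondecreasing $\chi_0$, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$, and set
\[
\chi(k)=\chi_0\Big(\frac{|v-\zeta|}{c_1\ell(\ell+k_0)}\Big).
\]
Then $|\nabla\chi|\le C/\ell$, and
\begin{equation}\label{cut}
\chi>0\ \Rightarrow\ t|v-\zeta|\ge c_1\lambda\ell;\qquad
\chi<1\ \Rightarrow\ \eta\ge\ell/4\ \text{ and }\ |a|\ge c .
\end{equation}
Define
\[
\Delta_\zeta=\diag(A_\zeta,\check a_\zeta),\qquad R_1=A_\zeta\beta/\check a_\zeta,\qquad R_2=\check a_\zeta\gamma A_\zeta^{-1},
\]
\[
T=\mat I{\chi R_1e^{-2i\theta}}01\ \ (v\ge\zeta),\qquad T=\mat I0{\chi R_2e^{2i\theta}}1\ \ (v\le\zeta),
\]
and let $M^{(1)}=m\Delta_\zeta^{-1}T^{-1}$.

\begin{lemma}\label{M1}
For each $x,t$, the matrix $M^{(1)}$ is bounded and locally Lipschitz in $\C_+$. It has continuous unitary boundary values on $\R\setminus\{\pm k_0\}$. Moreover $\db M^{(1)}=M^{(1)}(W_0+W_1)$, where $W_0$ and $W_1$ are the parts of $-\db T$ containing $\db R_j$ and $\db\chi$, respectively, and
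\begin{equation}\label{W}
|W_0|\le C_n\lambda^{-n}(1+|k|)^{-3},\qquad|W_1|\le C\ell^{-1}e^{-c\lambda\ell^2}.
\end{equation}
\end{lemma}

\begin{proof}
Outside $\mathcal O$ all factors are bounded. Where $\chi=1$,
\[
M^{(1)}=\begin{cases}
\big(FA_\zeta^{-1},\ a_\zeta(f-F\beta e^{-2i\theta})/a\big),&v>\zeta,\\
\big((F-f\gamma e^{2i\theta})A^{-1}\check A_\zeta,\ f/\check a_\zeta\big),&v<\zeta .
\end{cases}
\]
The regularity now follows from Proposition \ref{part} and Lemma \ref{ext}. On $\R$, the matrix $T\Delta_\zeta$ equals
\[
\mat{A_\zeta}{A_\zeta b^\dagger e^{-2i\theta}}0{\check a_\zeta}\ \ (v>\zeta),\qquad
\mat{A_\zeta}0{\check a_\zeta be^{2i\theta}}{\check a_\zeta}\ \ (v<\zeta).
\]
By \eqref{Az} its Gram matrix is \eqref{gram}, so $M^{(1)}$ is unitary. Finally,
\[
\db R_1=a_\zeta A_\zeta a^{-1}\db\beta,\qquad \db R_2=\check a_\zeta(\db\gamma)A^{-1}\check A_\zeta .
\]
Thus \eqref{flat}, \eqref{cut} and $\ell\ge\eta$ give $|W_0|\le C_n\eta^{2n}e^{-c\lambda\eta^2}(1+|k|)^{-3}$. The bound on $W_1$ follows from \eqref{cut}.
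\end{proof}

\subsection{Local models at $\pm k_0$}

Let $\zeta>0$ and $r_0=c_0\min(k_0,1)$, where $c_0$ is small enough that the disk $|k-k_0|\le r_0$ misses $\mathcal O$. Let $b_0$ be the Taylor polynomial of $b$ of degree four at $k_0$. For small $c_0$ the functions
\[
N=-\frac1{2\pi}\ln(I-b_0^*b_0),\qquad\nu_0=-\frac1{2\pi}\ln(1-b_0b_0^*)
\]
are analytic in the disk and bounded together with their first derivatives. They satisfy $Nb_0^*=\nu_0b_0^*$, $b_0N=\nu_0b_0$ and $\nu_0(k_0)=\nu(k_0)$.

\begin{lemma}\label{loc}
After decreasing $c_0$, there is a bounded analytic column $p$ in the disk, with $p^*p=1-e^{-2\pi\nu_0}$, such that for $\eta\ge\ell/4$
\begin{equation}\label{R}
\begin{aligned}
R_1&=e^{\pi\nu_0}(k-k_0)^{2i\nu_0}p+O(\ell^4/r_0^4),\\
R_2&=e^{-\pi\nu_0}(k-k_0)^{-2i\nu_0}p^*+O(\ell^4/r_0^4).
\end{aligned}
\end{equation}
\end{lemma}

\begin{proof}
Let $\Lambda=\diag\big((k-k_0)^{iN},\,e^{-\pi\nu_0}(k-k_0)^{-i\nu_0}\big)$. Since $N$ is Hermitian up to $O(\ell)$, the matrices $\Lambda^{\pm1}$ are bounded in the upper half-disk. So are $Y^{\pm1}$, where $Y=\Delta_\zeta\Lambda^{-1}$. On the diameter, $\Lambda^\dagger\Lambda$ is $\Delta_\zeta^\dagger\Delta_\zeta$ with $b$ replaced by $b_0$. Hence $Y^\dagger Y=I+O(\ell^5)$ there.

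Extend $Y$ to the lower half-disk by $(Y^*)^{-1}$. Its jump across the diameter is $O(\ell^5)$. The difference between $Y$ and the Cauchy integral of this jump is analytic and has bounded mean modulus over the disk, so it is bounded for $\ell\le r_0/2$. Expanding this difference and the Cauchy kernel at $k_0$, we obtain
\[
Y=H_0+O(\ell^4/r_0^4),\qquad|\eta|\ge\ell/4,
\]
where $H_0$ is a block diagonal cubic polynomial, bounded on the disk. As $Y^*Y=I$, the polynomial $H_0^*H_0-I$ vanishes to fourth order at $k_0$. On a smaller disk we may therefore replace $H_0$ by $H=H_0(H_0^*H_0)^{-1/2}$, which satisfies $H^*H=I$.

Write $H=\diag(H_1,h)$ and put $p=H_1b_0^*/h$. Then $p^*=hb_0H_1^{-1}$. Since $\beta=b_0^*+O(\ell^5)$ and $\gamma=b_0+O(\ell^5)$, \eqref{R} follows.
\end{proof}

In particular, the column
\begin{equation}\label{rhot}
\tilde\rho(\zeta)=\lim_{\eta\downarrow0}\,(i\eta)^{-2i\nu(k_0)}\,(a_\zeta A_\zeta)(k_0+i\eta)\,\rho^\dagger(k_0)=e^{\pi\nu(k_0)}p(k_0)
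\end{equation}
is well defined, and $|\tilde\rho(\zeta)|=|\rho(k_0)|$.

\begin{theorem}\label{model}
Let a column $y$, a row $\tilde y$ and a number $\nu$ with $|\mathrm{Im}\,\nu|\le1/2$ satisfy $\tilde yy=1-e^{-2\pi\nu}$. Put $\mathcal N=\nu y\tilde y/(1-e^{-2\pi\nu})$ and
\[
J_1=\mat I{e^{\pi\nu}z^{2i\nu}e^{iz^2/2}y}01,\qquad J_2=\mat I0{e^{-\pi\nu}z^{-2i\nu}e^{-iz^2/2}\tilde y}1 .
\]
There is a matrix $P(z;\nu,y,\tilde y)$, $0\le\arg z\le\pi$, with $\det P=1$ and the following properties.

(1) $P\diag(z^{i\mathcal N},z^{-i\nu})$ is entire in $z$ and analytic in the parameters.

(2) Uniformly for bounded parameters, $P$, $PJ_1^{-1}$ and $PJ_2^{-1}$ have the expansion $I+P_1/z+P_2/z^2+O(z^{-3})$ for $\arg z$ in compact subsets of $(0,\pi)$, $[0,\pi/2)$ and $(\pi/2,\pi]$, respectively. Here $P_2$ is block diagonal and
\[
P_1=\mat0{\alpha(\nu)y}{-\alpha^*(\nu)\tilde y}0,\qquad\alpha(\nu)=\frac{\Gamma(1+i\nu)}{\sqrt{2\pi}}e^{\pi\nu/2+3\pi i/4}.
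\]

(3) If $\nu$ is real and $\tilde y=y^\dagger$, then $PJ_1^{-1}$ is unitary for $z>0$ and $PJ_2^{-1}$ is unitary for $z<0$.
\end{theorem}

The proof is in the appendix. We apply the theorem for $|k-k_0|\le r$, where
\[
r=\min(r_0/2,\,1/\ln\lambda),\qquad\varepsilon=(r\sqrt\lambda)^{-1}\le C(\tau^{-1/2}+\lambda^{-1/2}\ln\lambda).
\]
Set
\[
z=(k-k_0)\sqrt{16t(k+2k_0)},\qquad y(k)=e^{-16itk_0^3}\big(16t(k+2k_0)\big)^{-i\nu_0(k)}p(k).
\]
Then $2\theta=16tk_0^3-z^2/2$, and $y$ is bounded by the choice of $r$. Let $T_0$ be $T$ with the $R_j$ replaced by the main terms in \eqref{R}, and define
\[
M^{(k_0)}=P\big(z;\nu_0(k),y(k),y^*(k)\big)\,T_0^{-1}.
\]
Where $\chi=1$, the matrix $T_0$ is exactly $J_1$ or $J_2$, and $\arg z$ stays away from $\pi/2$. Where $\chi<1$, $\arg z$ stays away from $0$ and $\pi$, and $T_0=I+O(e^{-c|z|^2})$. Also $z^{\pm i\mathcal N}=H_1z^{\pm iN}H_1^{-1}$ and $z^{\pm i\nu_0}$ are bounded, since $\ell\,|\ln z|\le C$. Consequently $M^{(k_0)}$ is uniformly bounded, has determinant $1$, is unitary on $\R$, and satisfies
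\begin{equation}\label{par}
\db M^{(k_0)}=-M^{(k_0)}\db T_0,\qquad M^{(k_0)}=I+\frac{P_1}z+\frac{P_2}{z^2}+O(\varepsilon^3)\quad(r/2\le\ell\le r).
\end{equation}
The model at $-k_0$ is its mirror image.

\subsection{The asymptotic formula}

Let $\phi$ be a smooth function of $\ell$, equal to $1$ for $\ell\le r/2$ and to $0$ for $\ell\ge r$, with $|\nabla\phi|\le C/r$. Near $k_0$, put $Q=M^{(k_0)}$ for $\ell\le r/2$ and $Q=\exp(\phi\ln M^{(k_0)})$ for $r/2\le\ell\le r$. Define $Q$ near $-k_0$ by the mirror symmetry, and let $Q=I$ elsewhere. For $\zeta<0$ let $Q\equiv I$.

The matrix $\hat M=M^{(1)}Q^{-1}$ is unitary on $\R$. Extended to $\C_-$ by $(\hat M^*)^{-1}$, it is bounded, and continuous off $\pm k_0$. Hence $\db\hat M=\hat M\hat W$ in the sense of distributions on $\C$, where $\hat W^*=-\hat W$ and
\[
\hat W=Q(W_0+W_1)Q^{-1}-(\db Q)Q^{-1}\quad\text{in }\C_+ .
\]
Let $\zeta>0$. We estimate $\hat W$ in three regions.
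\begin{itemize}
\item For $\ell\le r/2$, \eqref{R} gives $|W_1+\db T_0|\le C\ell^3r_0^{-4}e^{-c\lambda\ell^2}\le C\varepsilon^3/r$.
\item For $r/2\le\ell\le r$, both $W_1$ and $\db M^{(k_0)}$ are $O(\varepsilon^3/r)$. Hence $(\db Q)Q^{-1}=\db\phi\,\ln M^{(k_0)}+O(\varepsilon^3/r)$.
\item For $\ell\ge r$, \eqref{W} gives $|W_1|\le C\varepsilon^3r^3\ell^{-4}$.
\end{itemize}
By \eqref{W} and \eqref{par} we can thus write $\hat W=\hat W_1+\hat W_2+\hat W_3$ with
\begin{equation}\label{small}
\sup_k\iint_\C\frac{|\hat W_j(k')|}{|k-k'|}\,d^2k'\le C\varepsilon^j,\qquad\iint_\C|\hat W_j|\le Cr\varepsilon^j .
\end{equation}
Here $\hat W_1$ and $\hat W_2$ are supported in the two annuli. On the full annulus around $k_0$,
\[
\hat W_1=-\db\phi\;P_1/z,\qquad\hat W_2=-\db\phi\;(P_2-P_1^2/2)/z^2 .
\]
So $\hat W_1$ is block off-diagonal and $\hat W_2$ is block diagonal.

Liouville's theorem gives
\[
\hat M=I+\mathcal K(\hat M\hat W),\qquad\mathcal KX(k)=\frac1\pi\iint_\C\frac{X(k')}{k-k'}\,d^2k' ,
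\]
and hence $\hat M=I+\mathcal K\hat W_1+O(\varepsilon^2)$ uniformly. The second order part of $\hat M\hat W$ is $\hat W_2+(\mathcal K\hat W_1)\hat W_1$, which is block diagonal. The off-diagonal blocks of
\[
\lim_{k\to i\infty}k(\hat M-I)=\frac1\pi\iint_\C\hat M\hat W
\]
therefore equal $\frac1\pi\iint\hat W_1+O(r\varepsilon^3)$, and its diagonal blocks are $O(r\varepsilon^2)$. By the Cauchy--Pompeiu formula, the annulus around $k_0$ contributes
\[
X=\operatorname{Res}_{k=k_0}(P_1/z)=P_1|_{k=k_0}\big/\sqrt{48tk_0}
\]
to $\frac1\pi\iint\hat W_1$. The other annulus contributes $-\varsigma\bar X\varsigma$.

For $\zeta<0$ we have $\ell\ge k_0$. Then \eqref{W} gives directly $\hat M=I+O(\lambda^{-n}+e^{-c\tau})$ and $\iint|\hat M\hat W|=O(\lambda^{-n}+k_0e^{-c\tau})$.

In both cases $m=\hat MQT\Delta_\zeta$, with $Q=T=I$ for large $\eta$. For fixed $\zeta\neq0$ and $k\in\C_+\setminus Z$, the factors $\hat M,Q,T$ tend to $I$ as $t\to\infty$. Since $r\varepsilon^3=\lambda^{-3/2}r^{-2}$, formula \eqref{rec} now yields the first main result. In its statement, $\fm$ is the image under $v$ of the measure consisting of $\nu\,d\xi+d\omega$ and of masses $2\eta_j$ at the points $k_j$.

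\begin{theorem}\label{main}
Let $u_0\in S(\R)$ be arbitrary, and let $\mathcal I\subset\R$ be closed and disjoint from the compact null set $\V$. There is $M>0$ such that the following holds uniformly for $t\ge1$, $\zeta\in\mathcal I$ and $|x|\ge Mt^{1/3}$. If $x>0$, then
\begin{equation}\label{asym}
u(x,t)=\frac{u_{as}(x,t)}{\sqrt t}+O\Big(\frac{k_0^{-2}+\ln^2(tk_0)}{(tk_0)^{3/2}}\Big),
\end{equation}
where, with $\nu=\nu(k_0)$ and $\tilde\rho$ given by \eqref{rhot},
\begin{equation}\label{uas}
\begin{aligned}
u_{as}&=\frac{\nu e^{-\pi\nu/2}}{\sqrt{24\pi k_0}}\Big(e^{-i\Phi}\,\Gamma(i\nu)\,\tilde\rho_1(\zeta)+e^{i\Phi}\,\Gamma(-i\nu)\,\overline{\tilde\rho_2(\zeta)}\Big),\\
\Phi&=16tk_0^3+\nu\ln(48tk_0)+\pi/4,
\end{aligned}
\end{equation}
and $u_{as}=0$ if $\nu=0$. If $x<0$, then $u=O(t^{-1/3}(tk_0^3)^{-n})$ for every $n$. Moreover, locally uniformly in $\zeta\notin\V\cup\{0\}$ and $k\in\C_+$,
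\begin{equation}\label{lim}
m(\zeta t,t;k)\to\Delta_\zeta(k),\qquad\int_{\zeta t}^\infty|u|^2dx\to\fm((\zeta,\infty))\qquad(t\to\infty).
\end{equation}
\end{theorem}

By \eqref{lim} and \eqref{R}, $\Delta_\zeta$ and $\tilde\rho$ are continuous on $(0,\infty)\setminus\V$. We define the radiation, almost everywhere, by $u_{rad}=t^{-1/2}u_{as}$ for $x>0$ and $u_{rad}=0$ for $x<0$. From $|\tilde\rho|^2=e^{2\pi\nu}-1$ and $|\Gamma(i\nu)|^2=\pi/(\nu\sinh\pi\nu)$ we get
\begin{equation}\label{radb}
|u_{rad}|^2\,dx\le4\nu(k_0)\,dk_0 .
\end{equation}

\subsection{The polarization and the size of the error}

Suppose that $Z=\emptyset$. The formula of \cite{GLW} is \eqref{uas} with $A_\zeta$ replaced by $a_\zeta$ in \eqref{rhot}, that is, with $\tilde\rho$ replaced by
\[
\hat\rho=(2k_0)^{-2i\nu(k_0)}\exp\Big(2i\int_{-k_0}^{k_0}\frac{\nu(\xi)-\nu(k_0)}{\xi-k_0}\,d\xi\Big)\rho^\dagger(k_0).
\]
The argument given there for this replacement treats a function containing $e^{2i\theta}$ as analytic off $[-k_0,k_0]$ and vanishing at infinity, which it is not.

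\begin{proposition}
Fix $\zeta>0$ and let $u_0=\epsilon e^{ix-x^2}$ with $\epsilon>0$ small. Then $Z=\emptyset$ and $\tilde\rho\ne\hat\rho$. Hence the formula with $\hat\rho$ does not hold with error $o(t^{-1/2})$.
\end{proposition}

\begin{proof}
The Neumann series gives $a=1+O(\epsilon^2)$ and, in $C^1$,
\[
b=-\epsilon\sqrt\pi\,\big(e^{-(k+1/2)^2},\,e^{-(k-1/2)^2}\big)+O(\epsilon^3).
\]
Let $e$ be a unit column with $b(k_0)e=0$. Put $Y=A_\zeta\big(\frac{k-k_0}{k+k_0}\big)^{-iN(k_0)}$ and extend it to $\C_-$ by $(Y^*)^{-1}$. It is bounded, and its only jump is $Y_+=Y_-(I+E)$ on $(-k_0,k_0)$, where $E=Y_+^\dagger Y_+-I$. By \eqref{Az} and $N(k_0)e=0$,
\[
|E(\xi)|\le C\epsilon^2|\xi-k_0|,\qquad e^\dagger E(\xi)e=-|b(\xi)e|^2 .
\]
Now $Y-I$ is the Cauchy integral of $Y_-E$. So $\|Y_--I\|_2=O(\epsilon^2)$, and the vertical limit of $Y$ at $k_0$ is $I+\frac1{2\pi i}\int\frac{E\,d\xi}{\xi-k_0}+O(\epsilon^4)$. Since $\tilde\rho=Y(k_0)\hat\rho/\det Y(k_0)$ and $e\perp\hat\rho$,
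\[
\frac{\hat\rho^\dagger\tilde\rho}{|\hat\rho|^2}=e^\dagger Y(k_0)^{-1}e=1+\frac1{2\pi i}\int_{-k_0}^{k_0}\frac{|b(\xi)e|^2}{\xi-k_0}\,d\xi+O(\epsilon^4).
\]
The integral is at most $-c\epsilon^2$, so $\tilde\rho\neq\hat\rho$. The two versions of \eqref{uas} thus differ by a nonzero trigonometric polynomial in $\Phi$.
\end{proof}

\begin{proposition}
Let $u_0\neq0$ be real, with $Z=\emptyset$. There are a compact interval $J\subset(0,\infty)$ and $c>0$ such that, for all large $t_0$,
\[
\sup\{|u-u_{rad}|:\ x/t\in J,\ t_0\le t\le2t_0\}\ge c\,t_0^{-3/2}\ln^2t_0 .
\]
\end{proposition}

\begin{proof}
Here $b$ is a multiple of $(1,1)$, so $A_\zeta\rho^\dagger=a_\zeta\rho^\dagger$ by the uniqueness in Proposition \ref{part}. Thus $\tilde\rho=\hat\rho$ and $u_{rad}=2t^{-1/2}\mathrm{Re}(g(\zeta)e^{i\Phi})$, with $g$ smooth and $|g|^2=\nu/(24k_0)$. By \eqref{trace} we can choose $J$ on which $\nu\neq0$ and $\nu_\zeta\neq0$. For $\Phi_0=16tk_0^3$, $x/t\in J$ and any smooth $G$,
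\begin{multline}\label{wkb}
e^{-i\Phi_0}(\partial_t-\partial_x^3)(e^{i\Phi_0}G)=G_t+\zeta G_x+\frac G{2t}-6ik_0G_{xx}\\
+O(t^{-2}|G|+t^{-1}|G_x|+|G_{xxx}|).
\end{multline}
The equation is $u_t-u_{xxx}-4(u^3)_x=0$. Let $\mathcal R$ be its left side evaluated on $u_{rad}$. It consists of the harmonics $e^{\pm i\Phi}$ and $e^{\pm3i\Phi}$. In the coefficient of $e^{i\Phi}$, the term $i(\nu-24k_0|g|^2)gt^{-3/2}$ vanishes, and there remains
\[
g_1t^{-5/2}\ln^2t+O(t^{-5/2}\ln t),\qquad g_1=6ik_0\nu_\zeta^2g .
\]
Take $\varphi=e^{-i\Phi}\bar g_1\chi_1(\zeta)\chi_2(t/t_0)$, where $\chi_1,\chi_2\ge0$ are bump functions on $J$ and $[1,2]$. Repeated integration by parts in $x$ disposes of the other harmonics, so $|\iint\mathcal R\varphi\,dx\,dt|\ge ct_0^{-1/2}\ln^2t_0$. On the other hand,
\[
\iint\mathcal R\varphi=\iint(u-u_{rad})(\partial_t-\partial_x^3)\varphi+4\iint(u_{rad}^3-u^3)\varphi_x .
\]
On the support of $\varphi$, which has area $O(t_0^2)$, both $(\partial_t-\partial_x^3)\varphi$ and $u^2+u_{rad}^2$ are $O(1/t_0)$, by \eqref{wkb} and \eqref{asym}. The right side is therefore $O(t_0\sup|u-u_{rad}|)$.
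\end{proof}

\section{Soliton resolution}

\subsection{The solitons of a given velocity}

For $w\in\R$, let $B_w$ and $S_w$ be the parts of the Blaschke and singular factors in \eqref{can} with $v=w$. Thus $S_w$ comes from at most two atoms of $\omega$. Put $\fm_w=2\sum_{v(k_j)=w}\eta_j$ and
\[
\Delta_w=\diag\Big(\lim_{\zeta\uparrow w}A_\zeta,\ \lim_{\zeta\downarrow w}\check a_\zeta\Big),\qquad\det\Delta_w=\frac a{B_wS_w},
\]
where $\zeta\notin\V\cup\{0\}$. The first limit exists. Indeed, $A_\zeta^\dagger A_\zeta$ is monotone in $\zeta$ at each point of $\C_+$, by \eqref{lim} and Lemma \ref{apriori}. The quotient of two Montel limits is therefore analytic and unitary on an open set. It is thus constant, and equals $I$ by \eqref{unif}.

From now on $\Theta[\cdot]$ refers to $B=B_w$. For a mirror symmetric $X(k)$ as in Lemma \ref{pot}, we call
\begin{equation}\label{multi}
2i\lim_{k\to\infty}k\,\Theta[Xe^{i\theta\sigma}]_{13}
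\end{equation}
a \emph{multisoliton of $B_w$}. If $B_w$ is finite, this is the usual dressing of the zero solution \cite{TU}: the matrix $\Theta e^{-i\theta\sigma}$ solves \eqref{lax}, and \eqref{multi} solves \eqref{SS}. Degenerate choices of $X$ give fewer solitons, and $B_w=1$ gives zero.

If $B_w$ is infinite, the Laurent coefficients of the symmetric partial products in \eqref{BP} converge uniformly in $x,t$. By \eqref{lax}, all their derivatives are polynomials in these coefficients, so they converge too. Hence \eqref{multi} is again a smooth solution.

Let $u_w$ be the multisoliton with $X=m_0\Delta_w^{-1}$, and let $\Theta_w$ be its inner matrix. By \eqref{entire},
\begin{equation}\label{Thw}
\Theta_w(x,t)=\Theta[m(x,t)\Delta_w^{-1}].
\end{equation}

\begin{lemma}\label{sol}
We have $|u_w|\le\fm_w$ and $\|u_w\|_2^2=\fm_w$. For each $\epsilon>0$, the restriction of $u_w$ to $|x-wt|\ge\epsilon t$ tends to zero in $L^\infty$ and in $L^2$ as $t\to\infty$.
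\end{lemma}

\begin{proof}
By \eqref{BP}, $u_w=4\sum\eta_j(\Pi_j)_{13}$, which gives the first bound. By the local analytic version of \eqref{tri},
\[
\Theta_w=\Theta\Big[\mat I{\beta e^{-2i\theta}}0a\Delta_w^{-1}\Big]=\Theta\Big[\mat A0{\gamma e^{2i\theta}}1\Delta_w^{-1}\Big].
\]
Let $x-wt\to-\infty$ with $|x-wt|\ge\epsilon t$. Then $e^{-2i\theta}\to0$ uniformly near each zero of $B_w$, so $\Theta_w\to\diag(I,B_w)$ by Lemma \ref{pot}. If instead $x-wt\to+\infty$, the limit is block diagonal with last entry $1$. In both cases $u_w\to0$, while $i\lim_{k\to\infty}k(\Theta_w-I)_{33}$ tends to $\fm_w$ and to $0$, respectively. By \eqref{xeq} the $x$ derivative of this quantity is $-|u_w|^2$. The remaining assertions follow.
\end{proof}

\subsection{Local limits of the solution}

Let $t_n\to\infty$ and $x_n/t_n\to w\in\R$. By the $H^1$ bound and Montel's theorem, along a subsequence
\[
u(x_n+x,t_n)\to u_\infty(x),\qquad m(x_n+x,t_n;k)\to m_\infty(x;k)
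\]
locally uniformly, and $m_\infty$ solves \eqref{xeq} with potential $u_\infty$.

\begin{lemma}\label{inner}
The matrix $\Theta_\infty=m_\infty\Delta_w^{-1}$ is normalized and inner, with determinant $B_wS_w$, and $u_\infty=2i\lim_{k\to\infty}k(\Theta_\infty)_{13}$.
\end{lemma}

\begin{proof}
Lemma \ref{apriori} and \eqref{lim} give $F_\infty^\dagger F_\infty\le A_\zeta^\dagger A_\zeta$ for $\zeta<w$, and $|f_\infty|\le|\check a_\zeta|$ for $\zeta>w$. So the columns of $\Theta_\infty$ have length at most $1$, and its singularities are removable. Its determinant $B_wS_w$ has modulus $1$ a.e.\ on $\R$. By the equality case of Hadamard's inequality, $\Theta_\infty$ is unitary there. It is normalized by \eqref{unif}. It solves \eqref{xeq} because $\Delta_w$ commutes with $\sigma$, and expansion at $\infty$ gives the formula for $u_\infty$.
\end{proof}

The next lemma shows that an atom of $\omega$ leaves no localized profile, although it carries mass.

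\begin{lemma}\label{atom}
The function $u_\infty$ is the value at $t=0$ of a multisoliton of $B_w$.
\end{lemma}

\begin{proof}
Let $\omega$ have an atom of mass $\omega_*$ at $k_*$, with $v(k_*)=w$, and put $S=\exp(i\omega_*/(k_*-k))$. We work in a small disk $\mathcal H=\{|k-k_*|^2<\epsilon\eta\}$ tangent to $\R$. On its boundary, $|S|=e^{-\omega_*/\epsilon}$ except at $k_*$.

Use the local analytic version of \eqref{tri} at $k_*$. Since $a(k_*)=0$ and $f_0(k_*)\ne0$, we have $\beta(k_*)\neq0$. Hence $L=-\beta'\beta(k_*)^\dagger/(\beta(k_*)^\dagger\beta)$ is bounded and analytic in $\mathcal H$, and $L\beta=-\beta'$. Define
\[
Y=\big(\partial_km-i\theta_km\sigma-m\diag(L,0)\big)\adj m .
\]
With $G=\Psi G_1$, formulas \eqref{entire} and \eqref{tri} give
\[
Y=a(\partial_kG)G^{-1}+G\diag(-aL,a')G^{-1}.
\]
As $|a/S|\le1$, Cauchy's estimate shows that $(k-k_*)^2a'/S$ is bounded in $\mathcal H$. So $(k-k_*)^2Y/(tS)$ is bounded in $\mathcal H$ for each $(x,t)=(x_n,t_n)$. On $\partial\mathcal H\setminus\{k_*\}$ it is bounded uniformly in $n$, because $|m|\le C$, $|\partial_km|\le C/\eta$ and $|\theta_k|\le Ct$. By the maximum principle for bounded functions, the uniform bound holds in $\mathcal H$. Letting $n\to\infty$, we find at $x=0$
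\[
\big|(k-k_*)^2(w-12k^2)\det\Delta_w\cdot\Theta_\infty\sigma\adj\Theta_\infty\big|\le C|S|,\qquad k\in\mathcal H .
\]
For a nonzero bounded analytic $g$, the mass at $k_*$ of its singular measure, normalized as in \eqref{can}, is $-\limsup_{\eta\downarrow0}\eta\ln|g(k_*+i\eta)|$. This is the mean type formula \cite[Chapter 1]{dB}. The function $\det\Delta_w$ has no mass at $k_*$. Hence $S$ divides every entry of $\Theta_\infty\sigma\adj\Theta_\infty$. Doing this for each atom of $S_w$, we conclude that $B_w\Theta_\infty\sigma\Theta_\infty^{-1}$ is bounded in $\C_+$.

By Lemma \ref{pot} applied to the transpose, $\Theta_\infty(0;k)=X\Theta_s$ with normalized inner factors of determinants $B_w$ and $S_w$. They are mirror symmetric by uniqueness. The matrix $\Theta_s\sigma\Theta_s^{-1}$ is analytic in $\C_+$ and becomes bounded after multiplication by $B_w^2$, so it is bounded. It is Hermitian on $\R$, hence constant and equal to $\sigma$. Thus $\Theta_s$ is block diagonal, and
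\[
\Theta_\infty(x;k)\Theta_s^{-1}=\Psi_\infty(x;k)Xe^{ikx\sigma},
\]
where $\Psi_\infty$ is the entire fundamental solution for $u_\infty$. The right side is bounded on bounded subsets of $\C_+$, and the left side is bounded near $\infty$. This matrix is therefore inner, and equals $\Theta[Xe^{ikx\sigma}]$. The factor $\Theta_s$ does not affect the formula for $u_\infty$ in Lemma \ref{inner}.
\end{proof}

\subsection{The resolution theorem}

To pass from local limits to $L^2$, we need to know that the mass of the eigenvalues cannot spread out.

\begin{lemma}\label{tight}
For every $\epsilon>0$ there is $h>0$ such that, for all $t$, the set $\Omega=\{x:|u(x,t)|>h\}$ satisfies $\int_\Omega|u|^2\ge2\sum_j\eta_j-\epsilon$.
\end{lemma}

\begin{proof}
Draw small disjoint circles around finitely many eigenvalues, with $a\ne0$ on the circles. There $m^{\pm1}$ are bounded uniformly in $x,t$. Consider the potentials $u-s\,u1_{\R\setminus\Omega}$, $0\le s\le1$, and their coefficients $a^{(s)}$.

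If $a^{(s)}(k)=0$ at a point of a circle, the corresponding $x$ equation has a solution $\psi\neq0$ decaying at both ends. Then $\varphi=m^{-1}\psi$ satisfies $\varphi_x=(-ik\sigma+O(h))\varphi$. For small $h$ this gives $(\varphi^\dagger\sigma\varphi)_x\ge\eta|\varphi|^2$, which contradicts the decay. By the argument principle, $a^{(1)}$ has as many zeros as $a$ inside each circle.

Now $|a^{(1)}(i\eta)|$ is at most the modulus of the Blaschke product of these zeros. By \eqref{unif} it is at least $1-\eta^{-1}\int_\Omega|u|^2$. Letting $\eta\to\infty$, we see that $\int_\Omega|u|^2$ is at least twice the sum of their imaginary parts. It remains to take enough circles, of small enough radii.
\end{proof}

\begin{theorem}\label{res}
Let $u_0\in S(\R)$ be arbitrary. As $t\to\infty$, the following statements hold.

(1) The image of $|u|^2dx$ under $x\mapsto x/t$ converges weakly to $\fm$, and
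\[
\|u-u_{rad}\|_2^2\to\omega(\R)+2\sum_j\eta_j .
\]

(2) If $t_n\to\infty$ and $x_n/t_n\to w$, every locally uniform limit of $u(x_n+\cdot,t_n)$ is the profile of a multisoliton of $B_w$, and is zero if $w=\pm\infty$. In particular, $\|u\|_\infty\to0$ if there are no eigenvalues.

(3) Suppose that no atom of $\omega$ has the velocity of an eigenvalue. Then $\|u-\sum_wu_w\|_\infty\to0$, and for every finite set $\mathcal F\subset\R$
\[
\Big\|u-u_{rad}-\sum_{w\in\mathcal F}u_w\Big\|_2^2\to\omega(\R)+\sum_{w\notin\mathcal F}\fm_w .
\]

(4) Soliton resolution in $L^2$, in the sense that
\[
\inf_{\mathcal F\ \mathrm{finite}}\ \limsup_{t\to\infty}\Big\|u-u_{rad}-\sum_{w\in\mathcal F}u_w\Big\|_2=0,
\]
holds if and only if $\omega=0$.
\end{theorem}

\begin{proof}
(1) The weak convergence follows from \eqref{lim} and \eqref{trace}. Let $J$ be a finite union of compact intervals in $(0,\infty)\setminus\V$. By Theorem \ref{main}, $\|u-u_{rad}\|_{L^2(tJ)}\to0$ and $\|u\|_{L^2(tJ)}^2\to\int_{v(\xi)\in J}\nu\,d\xi$. Since $\V$ is null, \eqref{radb} shows that a suitable $J$ makes the norm of $u_{rad}$ outside $tJ$ uniformly small. Hence
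\begin{equation}\label{radl}
\|u_{rad}\|_2^2\to\int\nu\,d\xi,\qquad\langle u,u_{rad}\rangle\to\int\nu\,d\xi ,
\end{equation}
and \eqref{trace} gives the claim.

(2) Use Lemma \ref{atom} for finite $w$, and Theorem \ref{main} for $w=\pm\infty$.

(3) The series converges uniformly by Lemma \ref{sol}. For the first claim it suffices to consider sequences with $x_n/t_n\to w\in[-\infty,\infty]$ along which the local limits exist. The sum of the $u_{w'}(x_n,t_n)$ over $w'\ne w$ tends to zero by dominated convergence. If $w$ is not the velocity of an eigenvalue, then $u(x_n,t_n)\to0$ by (2). Otherwise $S_w=1$, and \eqref{Thw} with Lemmas \ref{pot} and \ref{inner} gives
\[
\Theta_w(x_n,t_n)\to\Theta[\Theta_\infty(0;\cdot)]=\Theta_\infty(0;\cdot).
\]
So $u_w(x_n,t_n)$ and $u(x_n,t_n)$ have the same limit. This proves the uniform convergence.

Take $\Omega$ from Lemma \ref{tight}. Its measure is at most $\|u_0\|_2^2/h^2$. For $w\neq w'$, the norm $\|u_wu_{w'}\|_\infty$ is at most $\fm_w\fm_{w'}$ and tends to zero. Therefore
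\[
\int_\Omega|u|^2=\sum_w\int_\Omega|u_w|^2+o(1),\qquad\int_\Omega u\bar u_w=\int_\Omega|u_w|^2+o(1).
\]
Since $\sum_w\|u_w\|_2^2=2\sum\eta_j$, the first relation gives $\int_{\R\setminus\Omega}|u_w|^2\le\epsilon+o(1)$. As $\epsilon$ is arbitrary, the second gives $\langle u,u_w\rangle\to\fm_w$. By Lemma \ref{sol} and \eqref{radb}, the functions $u_{rad}$ and $u_w$, $w\in\mathcal F$, are asymptotically orthogonal. Expanding the square and using \eqref{radl} and \eqref{trace} proves the second claim.

(4) If $\omega=0$, apply (3). For any datum, the asymptotic orthogonality just noted gives
\[
\lim_{t\to\infty}\Big\|u_{rad}+\sum_{w\in\mathcal F}u_w\Big\|_2^2\le\|u_0\|_2^2-\omega(\R).
\]
Since $\|u\|_2=\|u_0\|_2$, this excludes resolution when $\omega\neq0$.
\end{proof}

The obstruction in (4) does occur.

\begin{proposition}
For every small $\kappa>0$ there is a real $u_0\in S(\R)$ without eigenvalues for which $\omega$ is a point mass $\kappa$ at $0$. The solution satisfies $\|u\|_\infty\to0$, but
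\[
\lim_{t\to\infty}\|u-u_{rad}\|_2^2=\lim_{\epsilon\downarrow0}\lim_{t\to\infty}\int_{|x|<\epsilon t}|u|^2dx=\kappa .
\]
\end{proposition}

\begin{proof}
With principal square roots, let
\[
G(k)=\exp\Big(-\kappa\,e^{1-\sqrt{1-ik}}\big(i/k+\sqrt{i/k}\big)\Big),\qquad R=1-G .
\]
Uniformly in $\C_+$, $G=e^{-i\kappa/k}e^{-\kappa\sqrt{i/k}}e^{O(\kappa)}$, and the last two factors are outer. So the inner part of $G$ is $e^{-i\kappa/k}$, and $|G|\le3/2$ for small $\kappa$. On $\R$, the function $G$ is smooth and vanishes to infinite order at $0$. Moreover $R$ is a Schwartz function with $R(-k)=\overline{R(k)}$.

For real $u$, the $x$ equation reduces, on the span of $(1,1,0)^T/\sqrt2$ and $(0,0,1)^T$, to the $2\times2$ Zakharov--Shabat system with potential $\sqrt2u$ and the same $a$. By the bijectivity of its scattering map \cite{Z2}, there is a real Schwartz potential $u_+$ whose coefficient $a_+$ has no zeros in $\overline\C_+$ and whose RH problem has the jump
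\[
\mat10{\bar Re^{2ikx}}1\mat1{Re^{-2ikx}}01 .
\]
For $x\le0$, the solution $(F,f/a_+)$ of this problem in $\C_+$ is the second factor. Hence $u_+=0$ for $x\le0$, and $f=a_+(R,1)^T$ at $x=0$.

Put $u_0(x)=u_+(x)+u_+(-x)$. For a real even potential, the map $(\psi_1,\psi_2)(x)\mapsto(\psi_2,\psi_1)(-x)$ preserves solutions. The two Jost columns of $u_0$ at $x=0$ are therefore $a_+(1,R)^T$ and $a_+(R,1)^T$, so that
\[
a=a_+^2(1-R^2)=a_+^2\,G\,(2-G).
\]
The inner part of $a$ is $e^{-i\kappa/k}$, and Theorem \ref{res} gives the rest.
\end{proof}

\appendix
\section{Proof of Theorem \ref{model}}

Let $D_n$ be the parabolic cylinder function and $E_n(s)=s^{-n}e^{s^2/4}D_n(s)$. We use the following facts \cite[Chapter 16]{WW}. The function $D_n(s)$ is entire in $n$ and $s$, and $E_0=1$. In closed subsectors of $|\arg s|<3\pi/4$ we have $E_n(s)=1-n(n-1)/(2s^2)+O(s^{-4})$, locally uniformly in $n$. Finally,
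\begin{gather}
D_n'+\tfrac s2D_n=nD_{n-1},\qquad D_n'-\tfrac s2D_n=-D_{n+1},\label{A1}\\
D_n(s)=e^{\mp i\pi n}D_n(-s)+\frac{\sqrt{2\pi}}{\Gamma(-n)}e^{\mp i\pi(n+1)/2}D_{-n-1}(\pm is).\label{A2}
\end{gather}
With $z_1=e^{-i\pi/4}z$ and $z_2=e^{-3i\pi/4}z$, define
\[
P=\mat{I+\dfrac{E_{i\nu}(z_1)-1}{1-e^{-2\pi\nu}}\,y\tilde y}{\dfrac\alpha zE_{-i\nu-1}(z_2)\,y}{-\dfrac{\alpha^*}zE_{i\nu-1}(z_1)\,\tilde y}{E_{-i\nu}(z_2)} .
\]
The singularity at $\nu=0$ is removable, and Cauchy's estimate in $\nu$ keeps the expansions uniform there. This gives (1) and the expansion of $P$ in (2).

Formula \eqref{A2} can be written as
\begin{align*}
E_n(z_2)&=E_n(e^{i\pi}z_2)+\frac{\sqrt{2\pi}}{\Gamma(-n)}e^{i\pi n/2-i\pi/4}z^{-2n-1}e^{iz^2/2}E_{-n-1}(z_1),\\
E_n(z_1)&=E_n(e^{-i\pi}z_1)+\frac{\sqrt{2\pi}}{\Gamma(-n)}e^{3i\pi n/2+5i\pi/4}z^{-2n-1}e^{-iz^2/2}E_{-n-1}(z_2).
\end{align*}
Apply the first identity with $n=-i\nu,\,-i\nu-1$ and the second with $n=i\nu,\,i\nu-1$, and use $\alpha\alpha^*(1-e^{-2\pi\nu})=\nu$. We find that $PJ_1^{-1}$ is $P$ with $z_2$ replaced by $e^{i\pi}z_2$, and that $PJ_2^{-1}$ is $P$ with $z_1$ replaced by $e^{-i\pi}z_1$. This proves (2).

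Let $\mathcal D=\diag(z^{i\mathcal N},z^{-i\nu})e^{iz^2\sigma/4}$. By \eqref{A1}, the matrix $\psi=P\mathcal D$ solves
\begin{equation}\label{A3}
\psi'=\tfrac i2\big(z\sigma-[\sigma,P_1]\big)\psi .
\end{equation}
Hence $\det P$ is constant, and it equals $1$ by (2).

Under the hypothesis of (3), the coefficient in \eqref{A3} is skew-Hermitian for real $z$. The matrices $\mathcal D^{-1}J_j\mathcal D$ are constant, and on each real half-line $\mathcal D^{-1}$ is a constant matrix times a unitary one. So on its half-line, $PJ_j^{-1}$ is a solution of \eqref{A3} times a unitary matrix. The Gram matrix of that solution is constant, and it tends to $I$ by (2). This proves (3). \qed

\end{document}
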